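\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{\bf Solving Obstacle Problems with Polylogarithmically Many Linear Systems using Adjoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The known bounds on the number of linear systems needed to solve an obstacle problem with an $n\times n$ M-matrix are polynomial in $n$ or in the condition number. For symmetric matrices, the best one is of order $n^{1/3}$ up to logarithms. We show that a smoothed penalty method reaches accuracy $\eps$ in the maximum norm after $O(\log^2(M/\eps))$ Newton steps, where $M$ bounds the data. The constant is absolute, symmetry is not required, and the result also holds in function space. The proof rests on a mass bound for the adjoint of the regularized state equation. As consequences, complementarity problems with nonsymmetric M- and H-matrices, among them optimal stopping problems and Dynkin games, are solved in nearly linear time, and $\ell_2$ flow diffusion is solved with nearly linear work in polylogarithmic parallel time.
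\end{abstract}

{\footnotesize
\noindent\textbf{Key words:} Obstacle problem, linear complementarity problem, M-matrix, optimal stopping, adjoint methods, path following, complexity.

\noindent\textbf{AMS subject classifications:} 65K15, 90C33, 49J40, 60G40, 68Q25, 68W10.
}

\section{Introduction}

We study how many linear systems it takes to solve an obstacle problem. In discrete form, the task is to find $u\in\R^n$ with $u\le\varphi$ and $Au\le f$ such that, in every component, one of the two inequalities is an equality. Here, $A$ is an M-matrix. Up to signs, this system describes a membrane touching an obstacle, the value of an optimal stopping problem for a Markov chain, the clearing payments in a network of banks \cite{EN}, and flow diffusion in graph clustering \cite{FWY}. In the second and third example, $A$ is in general not symmetric.

If the contact set were known, a single linear system would suffice, and linear systems with M-matrices can be solved in nearly linear time \cite{AJSS,CKK}. The difficulty is therefore to locate the contact set. This raises the question of whether the obstacle problem is harder than the linear problem by more than a polylogarithmic factor.

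In \cite{Cha}, the problem is solved exactly with at most $n$ linear systems, and \cite{PC} extends this to H-matrices. Bounds of order $n$ also hold for policy iteration and the primal-dual active set method (cf.~\cite{BMZ,HIK}). Interior point methods take $\tilde O(\sqrt n)$ iterations \cite{KMY}, where $\tilde O$ hides logarithmic factors. Smoothing methods go back at least to \cite{CM}. The complexity bounds for smoothing in \cite{BX} are polynomial in a condition measure of the matrix. In function space, semi-smooth Newton methods for the penalized problem and path-following strategies are developed in \cite{IK,HK}, without a polylogarithmic bound on the total number of steps. Multigrid methods are fast in practice, but their known global rates deteriorate under mesh refinement (cf.~\cite{GK}). Two more recent results are closest to ours. In \cite{CPW}, Chen, Peng and Wang solve the problem for the Laplacian of an undirected graph in nearly linear time, by a sequential recursion based on graph sparsifiers. In \cite{Vla}, Vladu reduces the number of interior point iterations for symmetric M-matrices to $\tilde O(n^{1/3})$. For flow diffusion on $m$ edges, this gives parallel depth $\tilde O(n^{1/3})$ with work $\tilde O(n^{1/3}m)$. To our knowledge, it has remained open whether polylogarithmically many linear systems suffice, even for graph Laplacians, and whether nearly linear time is possible without symmetry.

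We answer both questions affirmatively. If $M$ bounds the suitably normalized data, then $\lceil16(2+\ln(M/\eps))^2\rceil$ Newton steps give accuracy $\eps$ in the maximum norm, in any dimension and in function space (Theorem~\ref{thm:main}). For H-matrices with positive diagonal and condition bound $K$, and for arbitrary monotone graphs in place of the obstacle, $O(\log K\log(K/\eps))$ linear systems give relative accuracy $\eps$ (Theorem~\ref{thm:matrix}). For box constraints, this yields nearly linear time. In the symmetric diagonally dominant case, it yields nearly linear work together with polylogarithmic depth (Theorem~\ref{thm:time}).

The method is taken from shape optimization. In \cite{LSW}, Luft, Schulz and Welker penalize and smooth the obstacle constraint. The adjoint of the resulting equation has the derivative of the penalty as a coefficient of order zero. Although this coefficient blows up, the adjoint stays under control, and so do the derivatives with respect to the shape. We apply this mechanism to two other quantities: the derivative with respect to the smoothing parameter, and the remainder of a Newton step. Several other ingredients are known as well. Adjoints are used to bound derivatives with respect to a regularization parameter in \cite{Eva} and, for obstacle problems, in \cite{CGT}. Bounded penalties originate in \cite{LS}, logistic smoothing appears in \cite{CM}, and exponential penalties arise in entropy-regularized stopping \cite{Don}. Newton's method is analyzed under a bound $|b''|\le Cb'$ on the nonlinearity in \cite{Bac}, and with maximum-norm neighborhoods in \cite{ALOW,CMTV}. Our observation is that one adjoint estimate bounds both the speed of the regularization path and the radius of Newton convergence, and that the two match up to a logarithm.

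Section~\ref{sec:class} introduces the class of problems. The regularization and the Newton iteration are analyzed in Section~\ref{sec:conv}. In Section~\ref{sec:alg}, we turn this analysis into bounds on running time and parallel depth.

\section{Problem class}\label{sec:class}

Let $\Omega$ be a measure space and $X=L^\infty(\Omega)$. The case $\Omega=\{1,\dots,n\}$, $X=\R^n$ is included. We write $\|\cdot\|$ for the maximum norm and for the induced operator norm, and we identify $D\in X$ with multiplication by $D$. Pointwise statements hold almost everywhere.

Let $A\colon\dom A\subset X\to X$ be linear and $M>0$. Let $b\colon\Omega\times\R\to[-M,M]$ be measurable and nondecreasing in its second argument. It may have jumps, and we suppress its first argument. We look for $u\in\dom A$ and $\xi\in X$ such that
\begin{equation}\label{eq:incl}
Au+\xi=0,\qquad b(u-)\le\xi\le b(u+).
\end{equation}

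\begin{assumption}[on the operator]\label{ass}
For every $D\in X$ with $D\ge0$, the map $A+D\colon\dom A\to X$ is bijective, and
\begin{equation}\label{eq:mass}
\|(A+D)^{-1}(Dg+r)\|\le\|g\|+\|r\|\qquad\forall g,r\in X.
\end{equation}
\end{assumption}

By an \emph{M-matrix} we mean an invertible matrix with nonpositive off-diagonal entries and nonnegative inverse. The following proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:ex}
Assumption~\ref{ass} holds in each of the following cases.
\begin{itemize}
\item[(a)] $A\in\R^{n\times n}$ satisfies $A_{ii}-\sum_{j\ne i}|A_{ij}|\ge1$ for all $i$.
\item[(b)] $A=H\cA$, where $\cA$ is an M-matrix with $\cA\one\ge0$ and $H\ge\|\cA^{-1}\one\|$.
\item[(c)] $A=H\cA$ with $H\ge\|\cA^{-1}\one\|$, where
\[
\cA y=-\sum_{i,j}\partial_j(a_{ij}\partial_iy)+\sum_id_i\partial_iy+a_0y
\]
on a bounded domain $\Omega\subset\R^d$. The coefficients are bounded and measurable, $(a_{ij})$ is uniformly elliptic, $a_0\ge0$, the associated form is coercive on $H^1_0(\Omega)$, and $\dom A=\{y\in H_0^1(\Omega)\cap X:\cA y\in X\}$.
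\end{itemize}
\end{proposition}

In cases (b) and (c), consider the obstacle problem
\begin{equation}\label{eq:obst}
u\le\varphi,\qquad\lambda:=f-\cA u\ge0,\qquad\lambda(u-\varphi)=0
\end{equation}
with $f,\varphi\in X$. In case (c), we require $\varphi\in H^1(\Omega)$, $\varphi\ge0$ on $\partial\Omega$ and $\cA\varphi\in X$. The problem has a unique solution, which obeys the Lewy--Stampacchia inequality
\[
0\le\lambda\le c:=\|(f-\cA\varphi)^+\|.
\]
For (c), see \cite[Chap.~5]{Rod}. For (b), note that $u_i=\varphi_i$ and $u\le\varphi$ imply $(\cA u)_i\ge(\cA\varphi)_i$. Hence $u$ solves \eqref{eq:incl} with $\xi=H(\lambda-f)$ and the exact penalty
\begin{equation}\label{eq:penalty}
b(t)=H\big(c\,\chi_{\{t\ge\varphi\}}-f\big),\qquad M=H(c+\|f\|).
\end{equation}

\begin{remark}\label{rem:adj}
Assumption~\ref{ass} is a statement about adjoints. Let $X=\R^n$ and let $p$ solve
\begin{equation}\label{eq:adj}
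A^Tp+Dp=e_i.
\end{equation}
The $i$-th component of $(A+D)^{-1}(Dg+r)$ equals $(Dp)^Tg+p^Tr$. Thus \eqref{eq:mass} says that $\|Dp\|_{\ell_1}\le1$ and $\|p\|_{\ell_1}\le1$ for all $i$, however large $D$ is. If $D$ is the derivative of a smoothed penalty, then \eqref{eq:adj} is the regularized adjoint equation of \cite{LSW} with a point source. For a Markov chain, $Dp$ is the distribution of the state in which the chain is stopped when it is stopped at rate $D$. Its mass is at most one because the chain stops at most once.
\end{remark}

\section{Convergence results for regularized states and Newton iterates}\label{sec:conv}

Let $\sigma(s)=1/(1+e^{-s})$ and $k=\sigma'$. The function $k$ is an even probability density with
\begin{equation}\label{eq:k}
0<k(s)\le\min\{\tfrac14,e^{-|s|}\},\qquad|k'(s)|\le k(s).
\end{equation}
For a smoothing parameter $\tau>0$, we set
\[
b_\tau(t)=\int_\R b(t-\tau s)\,k(s)\,ds
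\]
and write $b_\tau'$ for the derivative in $t$. For the penalty \eqref{eq:penalty}, this gives $b_\tau(t)=H(c\,\sigma((t-\varphi)/\tau)-f)$. The \emph{regularized state equation} is
\begin{equation}\label{eq:state}
Ay_\tau+b_\tau(y_\tau)=0.
\end{equation}
Assumption~\ref{ass} is in force throughout this section.

\subsection{State and adjoint equation}

We first compare the relevant derivatives of $b_\tau$ with $b_\tau'$, which is the coefficient in the adjoint equation.

\begin{lemma}\label{lem:smooth}
For all $\tau>0$ and $t,h\in\R$, we have
\begin{itemize}
\item[(i)] $|b_\tau|\le M$, $0\le b_\tau'\le M/(2\tau)$ and $|b_\tau''|\le b_\tau'/\tau$;
\item[(ii)] $|b_\tau(t+h)-b_\tau(t)-b_\tau'(t)h|\le b_\tau'(t)\,\tau\,\big(e^{|h|/\tau}-1-|h|/\tau\big)$;
\item[(iii)] $|\partial_\tau b_\tau|\le Lb_\tau'+1$ whenever $L\ge0$ and $\tau\ge Me^{-L}$.
\end{itemize}
\end{lemma}

\begin{proof}
The Stieltjes measure $db$ is nonnegative and has mass at most $2M$. By Fubini's theorem, $b_\tau(t)=b(-\infty)+\int\sigma((t-r)/\tau)\,db(r)$. With $s=(t-r)/\tau$, we obtain
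\[
b_\tau'(t)=\frac1\tau\int k(s)\,db(r),\qquad
\partial_\tau b_\tau(t)=-\frac1\tau\int s\,k(s)\,db(r).
\]
So (i) follows from \eqref{eq:k}. The last inequality in (i) gives $|b_\tau'(t+h)-b_\tau'(t)|\le(e^{|h|/\tau}-1)b_\tau'(t)$, and integration in $h$ yields (ii). Finally,
\[
|s|k(s)\le Lk(s)+(|s|-L)^+e^{-|s|}\le Lk(s)+e^{-L-1}.
\]
Therefore $|\partial_\tau b_\tau|\le Lb_\tau'+2Me^{-L-1}/\tau$, which implies (iii).
\end{proof}

The adjoint bound \eqref{eq:mass} contains the following maximum principle.

\begin{lemma}\label{lem:max}
Let $w\in\dom A$ and $\delta,\rho\ge0$. If $\sgn(w)Aw\le\rho$ on $\{|w|>\delta\}$, then $\|w\|\le\delta+\rho$.
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Let $z=\sgn(w)Aw$ and $\nu>0$. Define
\begin{align*}
D&=z^-/|w|,&g&=0,&r&=\sgn(w)z^+&&\text{on }\{|w|>\delta\},\\
D&=\nu,&g&=w+Aw/\nu,&r&=0&&\text{on }\{|w|\le\delta\}.
\end{align*}
Then $0\le D\in X$ and $(A+D)w=Dg+r$. By \eqref{eq:mass}, $\|w\|\le\delta+\|Aw\|/\nu+\rho$. Now let $\nu\to\infty$.
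\end{proof}

\begin{proposition}[Regularization path]\label{prop:path}
For each $\tau>0$, equation \eqref{eq:state} has a unique solution, and $\|y_\tau\|\le M$. If $L\ge0$ and $\tau\ge\tau'\ge Me^{-L}$, then
\begin{equation}\label{eq:speed}
\|y_\tau-y_{\tau'}\|\le(L+1)(\tau-\tau'),
\end{equation}
and every solution $u$ of \eqref{eq:incl} satisfies
\begin{equation}\label{eq:bias}
\|y_\tau-u\|\le(L+2)\tau.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:smooth}(i), the map $F(y)=y+A^{-1}b_\tau(y)$ is of class $C^1$ on $X$. Its derivative is $I+A^{-1}D$ with $D=b_\tau'(y)$. This operator has the inverse $I-(A+D)^{-1}D$, whose norm is at most $2$. By the Hadamard--L\'evy theorem, a $C^1$ map of a Banach space whose derivatives have uniformly bounded inverses is bijective (cf.~\cite[\S15]{Dei}). So $F$ has exactly one zero $y_\tau$. Moreover, $\|y_\tau\|=\|A^{-1}b_\tau(y_\tau)\|\le M$.

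To prove \eqref{eq:speed}, we average the adjoint coefficient between the two states, as in the appendix of \cite{LSW}. For $\theta\in[0,1]$, let $\tau(\theta)=\theta\tau+(1-\theta)\tau'$ and $y(\theta)=\theta y_\tau+(1-\theta)y_{\tau'}$. Set
\[
D=\int_0^1b'_{\tau(\theta)}(y(\theta))\,d\theta,\qquad
E=\int_0^1(\partial_\tau b)_{\tau(\theta)}(y(\theta))\,d\theta.
\]
Subtracting the two state equations gives
\[
(A+D)(y_\tau-y_{\tau'})=-(\tau-\tau')E.
\]
By Lemma~\ref{lem:smooth}(iii), $|E|\le LD+1$. Hence $E=Dg+r$ with $r=E/(LD+1)$ and $g=Lr$, where $\|r\|\le1$ and $\|g\|\le L$. Now \eqref{eq:speed} follows from \eqref{eq:mass}.

To prove \eqref{eq:bias}, let $w=y_\tau-u$, so that $Aw=\xi-b_\tau(y_\tau)$. Consider a point where $w>L\tau$. For $s\le L$, we have $y_\tau-\tau s>u$ and thus $b(y_\tau-\tau s)\ge\xi$. For $s>L$, we still have $b(y_\tau-\tau s)\ge\xi-2M$. Since $\int_L^\infty k\,ds\le e^{-L}$, we get $Aw\le2Me^{-L}\le2\tau$ at this point. In the same way, $-Aw\le2\tau$ where $w<-L\tau$. Lemma~\ref{lem:max} completes the proof.
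\end{proof}

\subsection{Newton iterates}

The algorithm decreases $\tau$ geometrically and performs one inexact Newton step for each value.

\begin{algo}[Path following]\label{alg:path}
Given $0<\eps\le M$, set
\[
L=2+2\ln(M/\eps),\quad N=\lceil4(L+2)^2\rceil,\quad q=(5e^L)^{-1/N},\quad\tau_j=5Mq^j,
\]
and $u_0=0$. For $j=1,\dots,N$:
\begin{enumerate}
\item Evaluate $D_j=b'_{\tau_j}(u_{j-1})$ and $g_j=D_ju_{j-1}-b_{\tau_j}(u_{j-1})$.
\item Compute any $u_j\in X$ with $\|u_j-v_j\|\le\tau_j/20$, where $(A+D_j)v_j=g_j$.
\end{enumerate}
Return $u_N$.
\end{algo}

We can now state the first main result.

\begin{theorem}[Number of Newton steps]\label{thm:main}
Let Assumption~\ref{ass} hold, let $u$ solve \eqref{eq:incl}, and let $0<\eps\le M$. Then Algorithm~\ref{alg:path} solves
\[
N=\big\lceil16\,(2+\ln(M/\eps))^2\big\rceil
\]
linear equations, and its output satisfies $\|u_N-u\|\le\eps$. Moreover, $\tau_j\ge Me^{-L}$, $0\le D_j\le e^L/2$ and $\|v_j\|\le2M$ for all $j$.
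\end{theorem}

\begin{proof}
We write $y_j=y_{\tau_j}$ and note that $\tau_N=Me^{-L}$. The proof has two parts:
\begin{itemize}
\item[1.] One Newton step reduces an error of at most $\tau_j/2$ to at most $\tau_j/5$.
\item[2.] The iterates satisfy $\|u_j-y_j\|\le\tau_j/5$ for all $j$.
\end{itemize}

\textbf{To 1.} Suppose that $\|u_{j-1}-y_j\|\le\tau_j/2$. The equations for $v_j$ and $y_j$ give
\[
(A+D_j)(v_j-y_j)=b_{\tau_j}(y_j)-b_{\tau_j}(u_{j-1})-D_j(y_j-u_{j-1}).
\]
By Lemma~\ref{lem:smooth}(ii), the right-hand side has the form $D_jg$ with $\|g\|\le(e^{1/2}-\frac32)\tau_j\le0.15\,\tau_j$. So \eqref{eq:mass} yields $\|v_j-y_j\|\le0.15\,\tau_j$. Adding the error of the linear solve, we get $\|u_j-y_j\|\le\tau_j/5$.

\textbf{To 2.} For $j=0$, we have $\|u_0-y_0\|\le M=\tau_0/5$. Suppose that the claim holds for $j-1$. We have
\[
1-q\le\frac{L+\ln5}{N}\le\frac1{4(L+2)},
\]
and therefore $(L+\frac32)(1-q)\le\frac3{10}$. The latter inequality is equivalent to $\frac15+(L+1)(1-q)\le\frac q2$. With \eqref{eq:speed}, it gives
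\[
\|u_{j-1}-y_j\|\le\Big(\frac15+(L+1)(1-q)\Big)\tau_{j-1}\le\frac{\tau_j}2.
\]
Part 1 now proves the claim for $j$.

It remains to collect the errors. Let $\ell=\ln(M/\eps)\ge0$. By part 2 and \eqref{eq:bias},
\[
\|u_N-u\|\le(L+3)Me^{-L}=(2\ell+5)e^{-\ell-2}\,\eps\le\eps.
\]
The bound on $D_j$ follows from Lemma~\ref{lem:smooth}(i). Finally, $\|v_j\|\le\|y_j\|+\tau_j/5\le2M$.
\end{proof}

\begin{corollary}[Obstacle problems]\label{cor:obst}
In cases (b) and (c) of Proposition~\ref{prop:ex}, let $M=H(\|f\|+\|(f-\cA\varphi)^+\|)$ and $0<\eps\le M$. The solution of \eqref{eq:obst} is obtained with error at most $\eps$ in the maximum norm from $\lceil16(2+\ln(M/\eps))^2\rceil$ linear problems with operators $\cA+D$, $D\ge0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with the penalty \eqref{eq:penalty}.
\end{proof}

\begin{remark}
Neither strict complementarity nor any regularity of the contact set is used, and the starting point is zero. The bound is also mesh independent. For instance, let $\cA$ be the standard finite difference discretization of $-\Delta$ on the unit cube. The barrier $x_1(1-x_1)/2$ shows that $H=1/8$ is admissible. If $f$ is bounded and $\varphi\in C^{1,1}$ is nonnegative on the boundary, then $M$ is bounded uniformly in the mesh size.
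\end{remark}

\begin{remark}
The tails of the smoothing function matter. For the piecewise polynomial smoothing used in the computations of \cite{LSW}, the derivative of the penalty vanishes on a half-line, so the bound $|b_\tau''|\le b_\tau'/\tau$ fails. For algebraic tails, the logarithm $L$ in Lemma~\ref{lem:smooth}(iii) becomes a power of $M/\tau$. Exponential tails avoid both effects.
\end{remark}

\section{Algorithmic aspects and complexity}\label{sec:alg}

From now on, $A\in\R^{n\times n}$ is an \emph{H-matrix with positive diagonal}. This means that the matrix $C$ with entries $C_{ii}=A_{ii}$ and $C_{ij}=-|A_{ij}|$ for $i\ne j$ is an M-matrix. Every M-matrix is of this type, with $C=A$. We consider the inclusion
\begin{equation}\label{eq:gen}
f_i-(Au)_i\in\beta_i(u_i),\qquad i=1,\dots,n,
\end{equation}
with maximal monotone graphs $\beta_i$ on $\R$. We speak of \emph{box constraints} if each $\beta_i$ is the normal cone of a nonempty closed interval with endpoints $\psi_i\le\varphi_i$, which may be infinite. The linear complementarity problem is the case $\psi=0$, $\varphi=\infty$. We assume that bounds
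\[
K\ge\|A\|\,\|C^{-1}\|,\qquad R\ge\|u\|
\]
are given. They enter the complexity only through logarithms.

The next algorithm scales the matrix and then applies Algorithm~\ref{alg:path} repeatedly to the remaining error.

\begin{algo}[Scaling and restarts]\label{alg:restart}
Let $0<\eps\le R$ be given.
\begin{enumerate}
\item Compute $w$ with $\one\le Cw\le3\cdot\one$. Set $W=\diag(w)$, $B=AW$, $\kappa=3K$, $z=0$ and $\delta=\|A\|R$.
\item While $\delta\|w\|>\eps$:
\begin{enumerate}
\item Set $M=\kappa\delta$ and $\gamma_i(t)=\beta_i(w_i(z_i+t))+(Bz-f)_i$. Truncate these graphs by
\[
b_i(t)=\sup\Big(\{-M\}\cup\big\{\min\{\eta,M\}:\eta\in\gamma_i(s),\ s\le t\big\}\Big).
\]
\item Run Algorithm~\ref{alg:path} for $B$ and $b$ with accuracy $\delta/(2\kappa)$. Add its output to $z$ and replace $\delta$ by $\delta/(2\kappa)$.
\end{enumerate}
\item Return $Wz$.
\end{enumerate}
\end{algo}

\begin{theorem}[Number of linear systems]\label{thm:matrix}
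Problem \eqref{eq:gen} has a unique solution $u$. Algorithm~\ref{alg:restart} approximates it with error at most $\eps$. It solves one linear system with $C$ and
\[
O\big(\log(2K)\,\log(2KR/\eps)\big)
\]
linear systems with matrices $A+D$, where $D\ge0$ is diagonal. All of these matrices have condition number $(2K)^{O(1)}$ with respect to $\|\cdot\|$, and relative accuracy $(2K)^{-O(1)}$ suffices in each solve. The implied constants are absolute.
\end{theorem}

\begin{proof}
A solution of $Cw=2\cdot\one$ with relative error $1/(2K)$ is admissible in step 1. Since $C^{-1}\ge0$, we have $w\ge0$ and $\|w\|\le3\|C^{-1}\|$. Moreover, $A_{ii}w_i\ge(Cw)_i\ge1$, so $w_i\ge1/\|A\|$. Consequently, $\|B\|\le\kappa$, $\|W\|\|W^{-1}\|\le\kappa$ and
\[
B_{ii}-\sum_{j\ne i}|B_{ij}|=(Cw)_i\ge1.
\]
By Proposition~\ref{prop:ex}(a), $B$ satisfies Assumption~\ref{ass}.

In the variable $x=W^{-1}u$, problem \eqref{eq:gen} reads
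\[
x_i=\big(B_{ii}+\beta_i(w_i\,\cdot)\big)^{-1}\Big(f_i-\sum_{j\ne i}B_{ij}x_j\Big).
\]
The resolvent is defined on all of $\R$ and has Lipschitz constant $1/B_{ii}$. So the right-hand side is a contraction in the maximum norm, and there is exactly one solution.

We claim that $\|x-z\|\le\delta$ throughout the loop. Initially, $\|x\|\le\|A\|R=\delta$. Suppose that the claim holds at the start of a round. Let $v=x-z$ and $\xi=-Bv$. Then $\xi_i\in\gamma_i(v_i)$ and $|\xi_i|\le\kappa\delta=M$. Since $\gamma_i$ is monotone, we get $b_i(t)\le\xi_i$ for $t<v_i$ and $b_i(t)\ge\xi_i$ for $t\ge v_i$. Thus $v$ solves \eqref{eq:incl} for $B$ and $b$. By Theorem~\ref{thm:main}, the round approximates $v$ with error at most $\delta/(2\kappa)$, which proves the claim. On termination, $\|u-Wz\|\le\delta\|w\|\le\eps$.

Initially, $\delta\|w\|\le3KR$, so there are at most $\lceil\ln(3KR/\eps)/\ln(6K)\rceil$ rounds. In each round, the ratio of $M$ to the accuracy is $2\kappa^2$. A round therefore takes $O(\log^2(2K))$ steps, and it has $e^L=4e^2\kappa^4$. This gives the stated number of systems.

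Their matrices are $B+D_j=(A+D_jW^{-1})W$. We have $\|(B+D_j)^{-1}\|\le1$ and $\|B+D_j\|\le\kappa+e^L/2$. Also, $\|v_j\|\le2M$, while the tolerance is at least $Me^{-L}/20$. Together with $\|W\|\|W^{-1}\|\le\kappa$, this proves the remaining assertions.
\end{proof}

To obtain running times, we count arithmetic operations, comparisons and evaluations of $\exp$ and $\ln$. \emph{Work} is the number of these operations, and \emph{depth} is the parallel time. We use three known results on a linear system $Sx=g$, where $S\in\R^{n\times n}$ has $m$ nonzero entries and a bound $K_S\ge\|S\|\|S^{-1}\|$ is given. Let $0<\eta<1$.
\begin{itemize}
\item[(S1)] If $S$ is an M-matrix, a randomized algorithm finds, with high probability, a solution with relative error $\eta$ using work $m\log^{O(1)}(2nK_S/\eta)$ \cite{AJSS,CKK}.
\item[(S2)] If $S$ is symmetric and diagonally dominant with positive diagonal, the same holds with depth $\log^{O(1)}(2nK_S/\eta)$ \cite{PS}.
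\item[(S3)] For any invertible $S$, the solution can be computed deterministically with work $n^{O(1)}$ and depth $O(\log^2(2n))$ \cite{Csa}.
\end{itemize}
The references use other norms. Passing to the maximum norm changes $K_S$ and $\eta$ by factors polynomial in $nK_S$, which does not affect these bounds.

\begin{theorem}[Work and depth]\label{thm:time}
Consider \eqref{eq:gen} with box constraints, let $A$ have $m$ nonzero entries, and let $0<\eps\le R$. A vector $\bar u$ with $\|\bar u-u\|\le\eps$ can be computed as follows.
\begin{itemize}
\item[(i)] In general, a randomized algorithm does so with expected work
\[
m\,\log^{O(1)}(2nK)\,\log(2R/\eps).
\]
\item[(ii)] If $A$ is symmetric and diagonally dominant, the same expected work can be achieved together with expected depth $\log^{O(1)}(2nK)\log(2R/\eps)$.
\item[(iii)] In general, a deterministic algorithm does so with depth
\[
O\big(\log^2(2n)\log(2K)\log(2KR/\eps)\big)
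\]
and with work polynomial in $n$, $\log K$ and $\log(R/\eps)$.
\end{itemize}
The randomized algorithms always return a correct answer.
\end{theorem}

\begin{proof}
We run Algorithm~\ref{alg:restart}. Let $c_i$ be the projection of $(Bz-f)_i$ onto $[-M,M]$. For box constraints, $b_i$ is a step function with the values $-M$, $c_i$ and $M$, and
\[
(b_i)_\tau(t)=-M+(M+c_i)\,\sigma\Big(\frac{t+z_i-\psi_i/w_i}\tau\Big)+(M-c_i)\,\sigma\Big(\frac{t+z_i-\varphi_i/w_i}\tau\Big).
\]
Here, $\sigma(\infty)=1$ and $\sigma(-\infty)=0$. Apart from its linear system, each step therefore costs work $O(m)$ and depth $O(\log(2n))$. Statement (iii) follows from Theorem~\ref{thm:matrix} and (S3).

For (i), the system with $C$ is solved by (S1). For the other systems, write $B+D_j=\Delta+P-Q$, where $\Delta$ is the diagonal part and $P,Q\ge0$ are the positive and negative parts of the off-diagonal entries. The standard doubling
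\[
\begin{pmatrix}\Delta-Q&-P\\-P&\Delta-Q\end{pmatrix}
\begin{pmatrix}v_j\\-v_j\end{pmatrix}=\begin{pmatrix}g_j\\-g_j\end{pmatrix}
\]
has a matrix with nonpositive off-diagonal entries and row sums at least $1$. This is an M-matrix whose inverse has norm at most $1$, and its own norm is $\|B+D_j\|$. So (S1) applies. For (ii), the matrices $C$ and $A+D_jW^{-1}$ are symmetric and diagonally dominant, and (S2) applies.

Finally, every solve can be checked. The condition on $w$ is tested directly. By \eqref{eq:mass}, a residual $\|(B+D_j)u_j-g_j\|\le\tau_j/20$ certifies step 2 of Algorithm~\ref{alg:path}. This test is passed once the relative error is below a threshold of size $(2K)^{-O(1)}$. If a test fails, we repeat the solve. The expected number of repetitions is bounded by a constant.
\end{proof}

\begin{remark}
Exact values of $\sigma$ are not needed. By \eqref{eq:mass}, for $D,\tilde D\ge0$,
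\[
\|(B+D)^{-1}g-(B+\tilde D)^{-1}\tilde g\|\le\|g-\tilde g\|+\|D-\tilde D\|\,\|\tilde g\|.
\]
Hence evaluating $\sigma$ and $\sigma'$ with absolute error $(2K)^{-O(1)}$ uses up only a fraction of the tolerance $\tau_j/20$.
\end{remark}

We give two applications. The first concerns a Markov chain with substochastic transition matrix $P$ of spectral radius less than one, running reward $f$ and stopping payoffs $\psi\le\varphi$. The value of the associated Dynkin game is the solution of
\begin{equation}\label{eq:dynkin}
u=\min\{\varphi,\max\{\psi,f+Pu\}\}.
\end{equation}
The case $\varphi=\infty$ is optimal stopping. The largest expected lifetime of the chain is $\|(I-P)^{-1}\|$. For a discount factor $\alpha<1$, it is at most $1/(1-\alpha)$.

\begin{corollary}[Optimal stopping and Dynkin games]
Let $I-P$ have $m$ nonzero entries, let $H\ge\|(I-P)^{-1}\|$, and set
\[
R=H\|f\|+\max\{\|\psi^+\|,\|\varphi^-\|\}.
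\]
For $0<\eps\le R$, the solution of \eqref{eq:dynkin} can be computed in all states with error at most $\eps$ using expected work $m\log^{O(1)}(2nH)\log(2R/\eps)$.
\end{corollary}

\begin{proof}
Equation \eqref{eq:dynkin} is \eqref{eq:gen} with box constraints and $A=I-P$, and $K=2H$ is admissible. Let $\delta=\max\{\|\psi^+\|,\|\varphi^-\|\}$. If $u_i>\delta$, then $u_i>\psi_i$ and hence $(Au)_i\le f_i$. If $u_i<-\delta$, then $u_i<\varphi_i$ and hence $(Au)_i\ge f_i$. Lemma~\ref{lem:max}, applied to $HA$, gives $\|u\|\le R$. Now use Theorem~\ref{thm:time}(i).
\end{proof}

For comparison, the standard bound for value iteration is $\tilde O(mH)$ operations. The second application is the problem treated in \cite{CPW,Vla}.

\begin{corollary}[Flow diffusion]
Let $\mathcal L$ be the Laplacian of a connected undirected graph with $n\ge2$ vertices, $m$ edges and weights in $[1,U]$. Let $\|d\|\le U$, $\one^Td\ge0$ and $E(x)=\frac12x^T\mathcal Lx+d^Tx$. For $0<\eps<1$, a vector $x\ge0$ with $E(x)\le\min_{y\ge0}E(y)+\eps$ can be computed with expected work $m\log^{O(1)}(nU/\eps)$ and expected depth $\log^{O(1)}(nU/\eps)$.
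\end{corollary}

\begin{proof}
Subtracting the smallest entry from a vector $x\ge0$ does not increase $E$. If $x\ge0$ has a zero entry and $E(x)\le0$, the Cauchy--Schwarz inequality along a path gives
\[
\frac{\|x\|^2}{2n}\le\frac12x^T\mathcal Lx\le nU\|x\|.
\]
So there is a minimizer $x^*$ with $\|x^*\|\le R_0:=2n^2U$. Let $\mu=\eps/(nR_0^2)$, and let $x_\mu\ge0$ minimize $E(x)+\frac\mu2x^Tx$. Comparison with $x^*$ yields $E(x_\mu)\le E(x^*)+\eps/2$ and $\|x_\mu\|\le\sqrt nR_0$.

The vector $x_\mu$ solves \eqref{eq:gen} with $A=\mathcal L+\mu I$, $f=-d$, $\psi=0$ and $\varphi=\infty$. We may take $K=1+2nU/\mu$. On $\{\|x\|\le2\sqrt nR_0\}$, the function $E$ has Lipschitz constant $(nU)^{O(1)}$. It thus suffices to apply Theorem~\ref{thm:time}(ii) with accuracy $\eps(nU)^{-O(1)}$ and to take the positive part of the output.
\end{proof}

\begin{remark}
The clearing equation $p=\min\{\bar p,e+\Pi^Tp\}$ of \cite{EN} is covered by Theorem~\ref{thm:time}(i) with $A=I-\Pi^T$, provided that $\Pi$ has spectral radius less than one. The other problem studied in \cite{Vla} is to find $x>0$ with $x_i(Ax)_i=1$ for all $i$, where $A$ is an M-matrix. This is \eqref{eq:gen} with $f=0$ and $\beta_i(t)=-1/t$ for $t>0$. If $\|A\|=1$, then $1\le A_{ii}x_i^2$ and $x=A^{-1}(1/x)$ give $1\le x_i\le K$. By Theorem~\ref{thm:matrix}, $O(\log(2K)\log(2K/\eps))$ linear systems suffice for this problem as well. In this case, evaluating $b_\tau$ requires one-dimensional integrals.
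\end{remark}

\begin{remark}
In the Boolean model, a depth polynomial in $\log n$ and $\log\log(1/\eps)$ with polynomial work is impossible unless $\mathrm{NC}=\mathrm P$, even for $K=3$. Take a monotone circuit with gates $1,\dots,n$ in topological order. A gate $g$ with inputs $i,j$ has the value $x_g=\min\{1,\max\{0,x_i+x_j-c_g\}\}$, where $c_g=1$ for AND and $c_g=0$ for OR. The numbers $u_g=4^{-g}x_g$ solve \eqref{eq:dynkin} with $(Pu)_g=4^{i-g}u_i+4^{j-g}u_j$, $f_g=-4^{-g}c_g$, $\psi_g=0$ and $\varphi_g=4^{-g}$. At the inputs of the circuit, we prescribe $\psi_g=\varphi_g=4^{-g}x_g$. Then $\|P\|\le1/2$, and accuracy $4^{-n}/3$ reveals the output. Evaluating monotone circuits is P-complete \cite{Gol}.
\end{remark}

\section{Conclusion}

For operators with a maximum principle, and for H-matrices with positive diagonal, an obstacle constraint increases the cost of a linear problem by at most a polylogarithmic factor. The reason is that the regularized adjoint puts at most unit mass on the penalty term. Newton's method then converges in a maximum-norm ball of radius comparable to $\tau$, while the regularization path moves only at logarithmic speed. Our bounds concern approximate solutions, and they depend on the logarithm of the data or of the condition number. They do not cover contact problems in elasticity or general Markov decision processes, and we have not tested the method numerically. It would be interesting to know whether one of the two logarithms in Theorem~\ref{thm:main} can be removed.

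\appendix
\section{Proof of Proposition~\ref{prop:ex}}\label{app}

\begin{proof}
(a) Let $(A+D)v=Dg+r$, and choose $i$ with $|v_i|=\|v\|$. The $i$-th equation gives
\[
(1+D_i)\|v\|\le D_i\|g\|+\|r\|.
\]
This proves both injectivity and \eqref{eq:mass}.

(b), (c) Since $(H\cA+D)^{-1}=H^{-1}(\cA+D/H)^{-1}$, it suffices to show that $\cA+D$ is bijective for all $0\le D\in X$, with
\begin{equation}\label{eq:two}
\|(\cA+D)^{-1}r\|\le H\|r\|,\qquad\|(\cA+D)^{-1}Dg\|\le\|g\|.
\end{equation}
In case (b), $\cA+D$ is again an M-matrix, so it obeys the comparison principle. In case (c), the equation $(\cA+D)v=r$ has a unique solution in $H_0^1(\Omega)$ by the Lax--Milgram lemma. The comparison principle holds by \cite[Thm.~8.1]{GT}, and $\cA^{-1}\one$ is bounded by \cite[Thm.~8.16]{GT}. In both cases, $\zeta=\cA^{-1}\one$ is nonnegative, and
\[
(\cA+D)\zeta\ge1,\qquad(\cA+D)\one\ge D.
\]
Comparison with $\pm\|r\|\zeta$ and with $\pm\|g\|\one$ gives \eqref{eq:two}. In particular, the solutions in case (c) are bounded and hence belong to $\dom A$.
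\end{proof}

\end{document}
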